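\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathsf B}
\newcommand{\Per}{\mathsf P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}

\title{The Lagrangian Willmore inequality and Oh's conjecture in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen the Lagrangian Willmore inequality in $\C^2$ by a symplectic term, so that it becomes an equality on every product torus. We then prove the corresponding inequality for area: each product torus minimizes area in its Hamiltonian isotopy class, uniquely up to unitary motions. This settles Oh's conjecture in $\C^2$. The area inequality is proved by filling the torus with special Lagrangian surfaces, obtained from an obstacle problem for sheaves, and comparing their actions with a planar convex body.
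\end{abstract}

\maketitle

\section{Introduction}

The product tori $T_{r_1,r_2}=S^1(r_1)\times S^1(r_2)$ are Lagrangian in $\C^2$, and the one with $r_1=r_2$ is the Clifford torus. Write $\vec H$ for the trace of the second fundamental form and $\W=\frac14\int|\vec H|^2\,d\mu$ for the Willmore energy. Then
\[
\Area(T_{r_1,r_2})=4\pi^2r_1r_2,\qquad \W(T_{r_1,r_2})=\pi^2\Big(\frac{r_1}{r_2}+\frac{r_2}{r_1}\Big).
\]
Marques and Neves \cite{MN} proved Willmore's conjecture that $\W\ge2\pi^2$ for tori in $\R^3$. The same bound for Lagrangian tori in $\C^2$ was conjectured by Minicozzi \cite{Min}, and was recently proved by Lee and Yeon \cite{LY} for all closed oriented immersed Lagrangian surfaces. Ni and Wang \cite{NW} have since obtained it for immersed tori in every codimension. Among product tori, only the Clifford torus attains this bound.

For the area, Oh \cite{Oh} showed that all product tori are Hamiltonian stable, and conjectured that they minimize in their Hamiltonian isotopy classes. Viterbo \cite{Vit} found a positive lower bound that is not sharp. For the Clifford torus, the sharp bound is known for Hamiltonian stationary competitors \cite{Anc} and for deformations inside the three-sphere \cite{ELS}. By \cite{Min,LY}, it would follow in general from the existence of a smooth minimizer, which was not known. In $\C^n$ with $n\geq3$, the conjecture fails for most product tori \cite{IO}.

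We prove sharp inequalities for both functionals, attained by all product tori. For a closed oriented Lagrangian surface with Lagrangian angle $\theta$ and Liouville form $\lambda_J$, set
\[
b(\Sigma):=\frac1{2\pi}\Big|\int_\Sigma d\theta\wedge\lambda_J\Big|.
\]
This number is invariant under Hamiltonian isotopies, and $b(T_{r_1,r_2})=\pi|r_2^2-r_1^2|$. By a unitary motion we mean a unitary map followed by a translation.

\begin{main}\label{thm1}
Every smooth Lagrangian immersion $X:\Sigma\to\C^2$ of a closed connected oriented surface satisfies
\[
\W(\Sigma)\ge2\pi^2\sqrt{1+\Big(\frac{2\pi\,b(\Sigma)}{\Area(\Sigma)}\Big)^2}.
\]
Equality holds if and only if $X$ is an embedding onto a product torus, up to a unitary motion.
\end{main}

\begin{main}\label{thm2}
If $\Sigma\subset\C^2$ is Hamiltonian isotopic to $T_{r_1,r_2}$, then
\[
\Area(\Sigma)\ge4\pi^2r_1r_2.
\]
Equality holds if and only if $\Sigma$ is the image of $T_{r_1,r_2}$ under a unitary motion.
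\end{main}

Theorem \ref{thm1} contains the main theorem of \cite{LY}, and its bound exceeds those of \cite{LY,NW} whenever $b\ne0$. Theorem \ref{thm2} is Oh's conjecture in $\C^2$, and may be viewed as the integrated form of Theorem \ref{thm1}. Indeed, put $R=\Area(\Sigma)/2\pi$. Along smooth mean curvature flow the actions $\pi r_k^2$ decrease at rate $2\pi$, and Theorem \ref{thm1} says that $\sqrt{R^2+b^2}-\pi(r_1^2+r_2^2)$ does not increase. Theorem \ref{thm2} says that this quantity is nonnegative. Our proof uses neither the flow nor an area minimizer.

Here is an outline. Lee and Yeon associate with $\Sigma$ a convex body $\B\subset\C$ of perimeter $\Area(\Sigma)$. Theorem \ref{thm1} is a short refinement of their argument. For Theorem \ref{thm2}, let $r_1<r_2$ and $a=\pi r_1^2$. For almost every $\tau\in(0,a)$ we construct a special Lagrangian surface with boundary on $\Sigma$, whose actions trace a horizontal segment in $\B$ at some height $c(\tau)$. The symplectic isoperimetric inequality on this surface bounds $c'(\tau)$ from below, and integration gives
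\begin{equation}\label{key}
a\le\frac1{4\pi}\int_{\B}\frac{d\mathcal H^2(z)}{\sqrt{|z|^2+b^2}}.
\end{equation}
The planar isoperimetric inequality then finishes the proof.

Several ingredients have precedents. Families of special Lagrangian cylinders with Lagrangian boundary were related to geodesics of Lagrangians by Solomon and Yuval \cite{SY}. For graphs, such geodesics are related to an obstacle problem by Darvas and Rubinstein \cite{DR}. To treat arbitrary tori, we pose the obstacle problem on a doubled sheaf of the kind used in \cite{Gui,AI}. Locally it becomes a problem for maps into a Euclidean building, to which the theory of Gromov and Schoen \cite{GS} applies. For the relation between such maps and holomorphic curves, see \cite{KNPS}.

Section \ref{s2} recalls the convex body, and Section \ref{s3} proves Theorem \ref{thm1}. We construct the sheaf in Section \ref{s4}, solve the obstacle problem in Section \ref{s5}, and obtain the special Lagrangian surfaces in Section \ref{s6}. Section \ref{s7} proves Theorem \ref{thm2}.

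\section{Preliminaries}\label{s2}

\subsection{Orthogonal complex structures}
We follow the notation of \cite{LY}. Let $z_k=x_k+iy_k$, let $J$ be multiplication by $i$, and let $\Omega=dz_1\wedge dz_2$. A constant orthogonal complex structure $L$ has symplectic form $\omega_L=\langle L\cdot,\cdot\rangle$ and Liouville form $\lambda_L=\frac12\langle Lz,dz\rangle$. Define $I$ and $K=JI$ by $\omega_I+i\omega_K=\Omega$, and put $I_s=\cos s\,I+\sin s\,K$ and $K_s=JI_s$. For a $1$-cycle $\gamma$, set $\A(\gamma)=\int_\gamma(\lambda_I+i\lambda_K)$.

The functions $x_1+ix_2$ and $y_1-iy_2$ are $I$-holomorphic coordinates. From now on, \emph{holomorphic} refers to $I$. The graph $y=\nabla h(x)$ is holomorphic exactly when $h$ is harmonic. On a holomorphic curve, $\omega_J$ vanishes and $\Omega$ is the area form.

\begin{lemma}\label{iso}
An integral $1$-cycle $\gamma$ of length $l$ satisfies
\[
l^2\ge4\pi\sqrt{|\A(\gamma)|^2+\big(\textstyle\int_\gamma\lambda_J\big)^2}.
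\]
If $\gamma$ is a nonempty immersed curve and equality holds, then $\gamma$ is one round circle, traversed once and positively, in an affine $L$-complex line. Here $L$ is the complex structure positively proportional to $(\int_\gamma\lambda_I)I+(\int_\gamma\lambda_K)K+(\int_\gamma\lambda_J)J$.
\end{lemma}
\begin{proof}
The square root equals $\int_\gamma\lambda_L$. Decompose $\gamma$ into closed curves $\gamma_k$ with $\sum l_k=l$ \cite[4.2.25]{Fed}. Wirtinger's inequality gives $4\pi\int_{\gamma_k}\lambda_L\le l_k^2$, with equality only for such circles; see \cite[Lemma 3.2]{LY}.
\end{proof}

\subsection{The Lagrangian angle and the convex body}
The angle $\theta$ is defined by $X^*\Omega=e^{i\theta}d\mu$, and $\vec H=J\nabla\theta$. Orient a regular fiber $\Gamma_s=\theta^{-1}(s)$ as the boundary of the side $\theta<s$. As $\lambda_J$ is closed on $\Sigma$, the number $\int_{\Gamma_s}\lambda_J=\pm b$ is independent of $s$. Put
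\[
\A(s)=\A(\Gamma_s),\qquad \rho(s)=\int_{\Gamma_s}\frac{dl}{|\vec H|},\qquad \nu=\theta_*\mu,\qquad R=\frac{\Area(\Sigma)}{2\pi}.
\]
The coarea formula gives $\rho\,ds\le\nu$. The next lemma is proved in \cite[Section 6]{LY} for embedded tori. We recall the argument, which needs only the surjectivity of $\theta$.

\begin{lemma}[Lee--Yeon]\label{body}
Let $\theta$ be surjective. There is a convex body $\B\subset\C$ of perimeter $2\pi R$ such that $\A(s)$ is a boundary point with outer normal $-ie^{is}$. Moreover,
\[
\int_0^{2\pi}\frac{|\A|}{\rho}\,ds\ge2\pi,
\]
and equality forces $\nu=R\,ds$ and $\A(s)=-iRe^{is}$.
\end{lemma}
\begin{proof}
Stokes' theorem gives $d\A=e^{is}\nu$, so $\A$ runs around a convex body with boundary length measure $\nu$. Let $h$ be the support function with respect to the point of $\B$ nearest to $0$. Then $0\le h\le|\A|$, so
\[
(2\pi R)^2=\Big(\int h\,ds\Big)^2\le\int\frac{|\A|}\rho\,ds\int h\,d\nu=2|\B|\int\frac{|\A|}{\rho}\,ds.
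\]
Now use $|\B|\le\pi R^2$. In case of equality, $\B$ is a disk and $\int|\A|\,ds=2\pi R$, so its center is $0$.
\end{proof}

\section{The Willmore inequality and its equality case}\label{s3}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $\theta$ is not surjective, then $b=0$ and $X$ is not an embedding \cite[Section 2.1]{LY}. Hence $\W\ge8\pi>2\pi^2$ by \cite{LiYau}. So let $\theta$ be surjective. The Cauchy--Schwarz inequality and Lemma \ref{iso} give
\[
\rho(s)\int_{\Gamma_s}|\vec H|\,dl\ge\operatorname{Length}(\Gamma_s)^2\ge4\pi\sqrt{|\A|^2+b^2}\ge4\pi\frac{R|\A|+b^2}{\sqrt{R^2+b^2}}.
\]
Divide by $\rho$ and integrate. Since $\int\rho\,ds\le2\pi R$, we have $\int\rho^{-1}ds\ge2\pi/R$. Together with Lemma \ref{body}, this yields
\[
4\W\ge\frac{4\pi}{\sqrt{R^2+b^2}}\Big(2\pi R+\frac{2\pi b^2}{R}\Big)=8\pi^2\sqrt{1+b^2/R^2}.
\]
Product tori give equality by direct computation.

Conversely, assume equality. Then $\nu=R\,ds$ and $\A=-iRe^{is}$. Almost every fiber is a circle of radius $r$, where $\pi r^2=\sqrt{R^2+b^2}$, and $|\vec H|=2\pi r/R$ along it. As $\nu$ is absolutely continuous, $|\vec H|$ has this value almost everywhere, hence everywhere. Thus $\theta$ is a submersion. Every fiber is then a positively oriented circle of radius $r$ in an affine complex line for
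\[
L_s=-\cos\psi\,K_s+\sin\psi\,J,\qquad\cos\psi=R/\sqrt{R^2+b^2},
\]
with $\psi$ constant.

Parametrize the fibers so that $X_t=L_s(X-C(s))$. Since $I_s$ rotates the tangent planes along $\Gamma_s$ and $r|\vec H|=2/\cos\psi$, we have
\[
X_s=-\tfrac12\cos\psi\,I_sX_t+\chi X_t
\]
for some function $\chi$. The operator $I_sL_s=-\cos\psi\,J-\sin\psi\,K_s$ is skew, so differentiating $|X_t|^2=r^2$ in $s$ gives $\chi_t=0$. Shifting $t$ by a function of $s$, we arrange $\chi=\frac12\sin\psi$. Then $X_s=\frac12J(X-C)$, and averaging in $t$ shows that $C$ is constant.

A unitary map takes any orthonormal pair to $(\cos\alpha,\sin\alpha)$, $(i\cos\alpha,-i\sin\alpha)$ for some $\alpha$. Hence, after a unitary motion,
\[
X=re^{is/2}(\cos\alpha\,e^{it},\sin\alpha\,e^{-it}).
\]
So $X$ covers a product torus. It is injective on each fiber of $\theta$, and is therefore an embedding.
\end{proof}

\section{Sheaves associated with the torus}\label{s4}

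\subsection{General position}\label{s41}
Let $\Sigma=\Phi(T_{r_1,r_2})$, where $\Phi$ is a compactly supported Hamiltonian diffeomorphism. To prove the inequality in Theorem \ref{thm2}, we may perturb $\Phi$ and the radii. Until Section \ref{s72} we assume that $a=\pi r_1^2$ and $b=\pi r_2^2-\pi r_1^2>0$ have rational ratio. The period group $\Per=\Z a+\Z b$ is then discrete.

Let $\Pi(x,y)=x$, and let $S$ be a primitive of $y\cdot dx$ on the universal cover of $\Sigma$. The \emph{front} is the $\Per$-periodic image of $(x,S)$. Off the caustic, the cover is locally a graph $y=\nabla u$ with $u=S$, and the real lift of the angle is
\begin{equation}\label{index}
\theta=\arctan\kappa_1+\arctan\kappa_2+\pi n,\qquad n\in\Z,
\end{equation}
where $\kappa_1,\kappa_2$ are the eigenvalues of $D^2u$. The orientation of $\Sigma$ is $(-1)^n$ times that of the graph, and $|\sin\theta|\,d\mu=|\Delta u|\,dx$.

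We take $\Sigma$ real analytic with generic front \cite{Arn}. Thus $\Pi|_\Sigma$ has finite fibers and corank at most one, and $\sin\theta\ne0$ at its critical points. Apart from finitely many points modulo $\Per$, the front is locally a smooth sheet, two transverse sheets, or a cusp edge $u=\alpha\pm\varrho^{3/2}$, with $\alpha,\varrho$ smooth and $d\varrho\ne0$. At a cusp edge, $n$ is larger by one on the lower branch.

The \emph{doubled front} in $\R^2\times(0,a)\times\R$, with coordinates $(x,\tau,t)$, consists of the sheets $t=S+j\tau$ for $j=0,1$. Such a sheet has \emph{type} $j$ and \emph{degree} $n-j$. Lifts with the same image have distinct degrees of the same parity, and we say that the image has each of these degrees. A point is \emph{ordinary} if the doubled front near it is empty, one smooth sheet, two transverse sheets, or one cusp edge. The other points lie over the curve $Y\subset\R^2$ formed by the caustic and the projected double curves of the front.

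Call $\tau$ \emph{good} if $\tau\notin\Per$ and the nonordinary points with this $\tau$ lie over a finite set $Z_\tau$ disjoint from $\Pi(\{\sin\theta=0\})$. We may assume that $0$ is a regular value of $\sin\theta$ and that all but finitely many $\tau$ are good. Indeed, the shear $y\mapsto y+\varepsilon x$ preserves the singularities of the front and adds $2\varepsilon$ to $\Delta u$. For generic $\varepsilon$, the set $\{\sin\theta=0\}$ is a regular level set, and its projection meets $Y$ in finitely many points and avoids the isolated singularities. The remaining nonordinary points solve $S(p)-S(p')\equiv\tau\pmod\Per$ on the compact subanalytic curve of pairs $(p,p')$ over $Y$. For all but finitely many $\tau$, the solution set is finite and avoids any given finite set.

\subsection{The doubled sheaf}
Fix $\ell_0>\max_\Sigma|y|$, and write
\[
(x,\tau,t)\preceq(x',\tau',t')\quad\text{if}\quad t'-t\ge\ell_0|x'-x|+(\tau'-\tau)_+.
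\]
All vector spaces are over $\mathbb F_2$. A family of vector spaces is \emph{left-continuous} if its value at $t$ is the direct limit of its values at $t'\uparrow t$.

\begin{lemma}\label{sheaf}
There are finite-dimensional spaces $M(x,\tau,t)$, with linear maps $M(p)\to M(p')$ for $p\preceq p'$ that are compatible with composition. The family is left-continuous and $b$-periodic in $t$, and vanishes for large $|x|$.

Near an ordinary point, $M=E^+/E^-$, where $E$ is a fixed finite-dimensional space, the maps are induced by its identity, and
\[
E^-=\operatorname{span}\{f:t>u_f\}\ \subset\ E^+=\bigcap_{t\le u_g}\ker g\ \subset\ E.
\]
There is one vector $f\in E$ for each smooth sheet $t=u_f$ of degree $-1$ through the point, and one covector $g\in E^*$ for each smooth sheet $t=u_g$ of degree $0$. A cusp edge contributes only if it joins a lower branch of degree $0$ to an upper branch of degree $-1$. In that case $g(f)=1$, and $u_f,u_g=\alpha\pm\varrho_+^{3/2}+j\tau$.
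\end{lemma}
\begin{proof}
We begin with $T_{r_1,r_2}$. For $k=1,2$ and $n\in\Z$, put
\[
S_k^n(x_k)=(-1)^n\int_{-\infty}^{x_k}\sqrt{(r_k^2-s^2)_+}\,ds-\lfloor n/2\rfloor\pi r_k^2.
\]
These $C^1$ functions are nonincreasing in $n$. We have $S_k^{n+1}=S_k^n$ on $x_k\le-r_k$ for even $n$, and on $x_k\ge r_k$ for odd $n$. Over the rectangle $|x_k|\le r_k$, the functions $S_1^{n_1}+S_2^{n_2}$ are the sheets of the front, and \eqref{index} holds with $n=n_1+n_2$.

For each $(n_1,n_2)\in\Z^2$ take two generators. The first, $e$, has degree $n_1+n_2$ and level $S_1^{n_1}+S_2^{n_2}$. The second, $e'$, has degree one less and level larger by $\min(\tau_+,a)$, where $\tau\in\R$. Let $\partial$ be the sum of the two operators that raise $n_1$ and $n_2$ by one. In characteristic two, $\partial^2$ lowers levels by at least $a$. Therefore
\[
de=\partial e+(\partial^2e)',\qquad de'=e+(\partial e)'
\]
defines a differential of degree one that does not raise levels. Replacing each generator by the constant sheaf on $\{t>\text{level}\}$, we obtain a complex of sheaves on $\R^4$. The shift of $(n_1,n_2)$ by $(2,-2)$ shows that it is $b$-periodic.

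This complex is acyclic over $x_1<-r_1$. A contracting homotopy lowers $n_1$ by one when $n_1$ is odd and kills the other generators. The other three sides of the rectangle are similar. So for $0<\tau<a$, the nonzero part of the microsupport lies in the downward conormals of the doubled front. The microstalk at a smooth point, that is, the cone of the map from below the sheet to above it, has dimension one in each degree of the sheet and is zero otherwise.

Now apply the sheaf quantization of $\Phi$ \cite{GKS}, with $\tau$ as a parameter. This equivalence commutes with translation in $t$, is the identity for large $|x|$, and moves the microsupport by the lift of $\Phi$. Microstalks are transported with the shift given by the Maslov index \cite[Section 7.5]{KS}, that is, by \eqref{index}. We obtain a complex $\mathcal G$ with the same properties for the doubled front of $\Sigma$. For the use of unbounded complexes in this theory, see \cite[Parts 1 and 2]{Gui}.

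Let $M=H^0(\mathcal G)$. The microsupport is nonpositive on the cone defining $\preceq$. By the cut-off lemma \cite[Proposition 5.2.3]{KS}, $\mathcal G$ is pulled back from the topology of open sets invariant under this cone. This gives the maps and the left-continuity.

Near an ordinary point we use the standard local forms \cite[Section 3]{STZ}. Let $G$ be the constant complex, with zero differential, given by the stalk below the front. At one or two smooth sheets, the cone of $G\to\mathcal G$ is the direct sum of the microstalks placed on the sets $\{t>u\}$. Thus $\mathcal G$ is obtained from $G$ by adjoining a generator of level $u$ for each degree of each sheet, with constant differential in $G$. Let $E$ be the space of all cocycles of degree $0$. Let the $f$ be the differentials of the new generators of degree $-1$, and let the $g$ be the coordinates of those of degree $0$. This gives the asserted form.

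At a cusp edge, $\mathcal G$ is the direct sum of $G$ and the microstalk of the lower branch placed on $\{\alpha-\varrho_+^{3/2}<t-j\tau\le\alpha+\varrho_+^{3/2}\}$. This also has the asserted form. Finally, $\dim M$ is finite, because it is zero for large $|x|$ and changes by at most one across a sheet.
\end{proof}

\section{An obstacle problem}\label{s5}

\subsection{Filtrations}
A \emph{filtration} of a finite-dimensional space $V$ is a function $v:V\setminus0\to\R$ such that each $\{v<t\}\cup\{0\}$ is a subspace; we put $v(0)=-\infty$. Any two filtrations $v,v'$ are diagonal in a common basis $(e_i)$, meaning that $v(\sum c_ie_i)=\max_{c_i\ne0}v(e_i)$, and likewise for $v'$. The \emph{heights} $v_i=v(e_i)$ and the \emph{relative position} $w_i=v'_i-v_i$ are well defined as multisets. Put $\tr v=\sum v_i$. The dual filtration $v^*(g)=\max_{g(e)\ne0}(-v(e))$ has heights $-v_i$.

With the distance $|w|=(\sum w_i^2)^{1/2}$, the filtrations form a Euclidean building whose finitely many apartments correspond to bases. We write $v+\eta w$, for $0\le\eta\le1$, for the geodesic with heights $v_i+\eta w_i$.

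Let $v,v'$ be Lipschitz maps from a disk to this building. The disk is a finite union of closed sets on which both are diagonal in a fixed basis. So the \emph{slopes} $\nabla v_i$ and the gradients $\nabla w_i$ are defined almost everywhere. The energy $\E(v)=\int\sum|\nabla v_i|^2$ satisfies
\begin{equation}\label{quad}
\E(v+\eta w)=\int\sum|\nabla v_i+\nabla(\eta w_i)|^2
\end{equation}
for Lipschitz $\eta$. In particular, it is convex along geodesics.

Given $f\in V\setminus 0$ and a Lipschitz function $u$, we \emph{truncate} $v$ by adjoining $f$ to $\{v<t\}$ for $t>u$. This replaces the height $v(f)$ by $\min(v(f),u)$ and keeps the others. With $m=(v(f)-u)_+$, the energy changes by
\begin{equation}\label{trunc}
-\int\big(2\nabla u\cdot\nabla m+|\nabla m|^2\big).
\end{equation}
If $m$ has compact support and $\Delta u\in L^1$, this is at most $2\int m\,\Delta u$.

\subsection{The minimizing submodules}
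Fix $\ell>\ell_0$ and let $M_\tau=M(\cdot,\tau,\cdot)$. A \emph{submodule} $P\subset M_\tau$ is a $b$-periodic, left-continuous family of subspaces that is preserved by the maps with $t'-t\ge\ell|x'-x|$. Near an ordinary point, $P=F/E^-$ with $E^-\subset F\subset E^+$. For each $e\in E$, the set where $e\in F$ is the region above an $\ell$-Lipschitz graph.

Hence, near almost every $x$, the function $\dim P$ is a constant plus a locally finite sum $\sum\pm\one_{\{t>h_i(x)\}}$ with Lipschitz $h_i$. Define
\[
\E(P)=\int_{\R^2}\sum\pm|\nabla h_i|^2\,dx,
\]
where the sum is over one period. Two Lipschitz functions have the same gradient almost everywhere on the set where they agree. So $\E(P)$ depends only on the function $\dim P$, and does so additively. Since $\dim P$ is periodic and can decrease only at the front, it has a uniformly bounded number of jumps per period. The integrand is therefore uniformly bounded.

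The spaces $M(p)$ are finite sets. By a diagonal argument, every sequence of submodules has a subsequence along which the Lipschitz graphs above converge to those of a submodule. Locally, the integrand is the Dirichlet integrand of the heights of $F$, minus a term independent of $P$. Thus $\E$ is lower semicontinuous. We let $P_\tau$ be a minimizer for which the integral of $\dim P_\tau$ over a period is least.

\begin{lemma}\label{funct}
The family $(P_\tau)$ is preserved by all the maps $M(p)\to M(p')$, $p\preceq p'$.
\end{lemma}
\begin{proof}
Translation by $p'-p$ gives a morphism $\Theta$ from $M_\tau$ to a translate of $M_{\tau'}$. Let $P=P_\tau$, and let $P'$ be the translate of $P_{\tau'}$. As in the Harder--Narasimhan argument,
\[
\dim(P\cap\Theta^{-1}P')+\dim(P'+\Theta P)=\dim P+\dim P'.
\]
The same identity holds for $\E$, so $P\cap\Theta^{-1}P'$ is a minimizer. By the choice of $P$, it equals $P$.
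\end{proof}

Let $(x_0,\tau_0,t_0)$ be ordinary, and write $P_\tau=F/E^-$ near it. Let $F_-\subset F_+$ be the values of $F(x_0,\tau_0,\cdot)$ just below and just above $t_0$. By Lemma \ref{funct}, for $(x,\tau)$ close to $(x_0,\tau_0)$ the family $F(x,\tau,\cdot)$ passes from $F_-$ to $F_+$ within a short interval around $t_0$. It thus defines a filtration $v_\tau(x)$ of $V=F_+/F_-$. Each function $v_\tau(e)$ is $\ell_0$-Lipschitz in $x$, and
\begin{equation}\label{mono}
v_\tau\le v_{\tau+\delta}\le v_\tau+\delta\qquad(\delta\ge0).
\end{equation}
The inclusions $E^-\subset F\subset E^+$ become the \emph{upper} and \emph{lower constraints}
\begin{equation}\label{constr}
v(f)\le u_f,\qquad v^*(g)\le-u_g.
\end{equation}

The map $v_\tau$ minimizes energy among all compactly supported Lipschitz perturbations $v_\tau+w$ that satisfy \eqref{constr}. Indeed, for small $\varepsilon$, the map $v_\tau+\varepsilon w$ satisfies \eqref{constr} and has slopes bounded by $\ell$. Extended periodically, it defines a competitor for $P_\tau$, and convexity gives the claim.

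\subsection{Regularity}
We use the following results of \cite[Theorems 2.4 and 6.4]{GS}; see also \cite[Theorem 1.1]{BDM}. The energy minimizing map $h$ from a disk $B_r$ to the building, with given boundary values, is locally Lipschitz and satisfies $\sup_{B_{r/2}}|\nabla h|^2\le Cr^{-2}\E(h)$. Off a closed set of Hausdorff dimension zero, it locally takes values in one apartment.

Consequently, the functions $p_k(h)=\sum_i(\partial_1h_i-i\partial_2h_i)^k$ are holomorphic off a removable set, and hence everywhere. So the slopes of $h$ form a holomorphic chain over $B_r$.

\begin{lemma}\label{cont}
The multiset of jets $(v_i,\nabla v_i)$ of $v=v_\tau$ has a representative that is continuous in $(x,\tau)$. Where no constraint is active, $\tr v$ is harmonic and the slopes form a holomorphic chain.
\end{lemma}
\begin{proof}
Let $G=2\sum|\Delta u|$, summed over the constraints. At a cusp edge, $|\Delta u|\le C(1+|\varrho|^{-1/2})$. Hence $G\in L^{3/2}$ and $\int_{B_r}G\le Cr^{3/2}$.

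Any compactly supported perturbation $v+w$ can be made to satisfy \eqref{constr} by truncating at the upper constraints and then, dually, at the lower ones. The second step preserves the upper constraints, because $g(f)\ne0$ implies $u_g\le u_f$. Truncation fixes $v$ and does not increase $\max|w_i|$, so each $m$ in \eqref{trunc} is at most $|w|$. Thus
\begin{equation}\label{almost}
\E(v+w)\ge\E(v)-\int G|w|.
\end{equation}
Let $\eta\ge0$ be a test function. Comparing $v$ with $v\pm\varepsilon\eta$, and with its truncation at $(e,v(e)-\varepsilon\eta)$, we obtain
\begin{equation}\label{sub}
|\Delta\tr v|\le CG,\qquad\Delta v(e)\ge-G\quad(e\in V\setminus0).
\end{equation}
Suppose that $v$ and $v'$ both satisfy \eqref{almost}, and let $w$ be their relative position. Comparing them with $v+\varepsilon\eta w$ and $v'-\varepsilon\eta w$, and using \eqref{quad}, we find
\begin{equation}\label{cacc}
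\tfrac12\Delta|w|^2\ge|\nabla w|^2-G|w|.
\end{equation}
If $v$ and $v'$ minimize under the same constraints, these competitors are admissible, and \eqref{cacc} holds with $G=0$.

Take for $v'$ the harmonic replacement $h$ of $v$ on $B_r$. Then \eqref{cacc} gives $\Delta|w|\ge-G$, with zero boundary values, so $|w|\le Cr^{3/2}$. If there are no constraints, this argument gives $v=h$, which proves the second assertion. In general, \eqref{cacc} now yields $\int_{B_{r/2}}|\nabla w|^2\le Cr^3$, and hence
\[
\int_{B_{r/2}}|p_k(v)-p_k(h)|\le Cr^{5/2}.
\]
Since $p_k(h)$ is holomorphic and bounded on $B_{r/2}$, the mean oscillation of $p_k(v)$ on $B_{r'}$ is at most $C(r'/r+r^{5/2}/r'^2)$ for $r'<r/4$. Choose $r=r'^{6/7}$. Campanato's criterion shows that $p_k(v)$ is H\"older continuous, uniformly in $\tau$.

By \eqref{mono} and \eqref{cacc}, $p_k(v_\tau)$ is continuous in $\tau$ in $L^1$, and therefore uniformly. The $p_k$ determine the multiset of slopes, which is thus continuous.

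Finally, near any point the distinct heights determine a constant flag in $V$. The filtrations on its graded pieces also satisfy \eqref{almost}. Applying the above to them gives the continuity of the jets.
\end{proof}

\begin{lemma}\label{split}
Let $y^1,\dots,y^k$ be the distinct slopes at $(x_0,\tau_0)$. There is a decomposition $V=V_1\oplus\dots\oplus V_k$ such that, for $(x,\tau)$ near $(x_0,\tau_0)$, the filtration $v_\tau(x)$ is the direct sum of its restrictions to the $V_i$. At $(x_0,\tau_0)$, all slopes on $V_i$ equal $y^i$.
\end{lemma}
\begin{proof}
By Lemma \ref{cont}, the nearby jets fall into $k$ groups according to their slopes. The ordered heights in group $i$ are continuous selections of Lipschitz functions. They are therefore Lipschitz, with gradients close to $y^i$. For $\tau=\tau_0$, they are differentiable at $x_0$ with gradient $y^i$.

Choose coordinates with $x_0=0$ and $y^1_1<y^i_1$ for $i>1$. Let $q$ be the size of the first group, and let $\sigma$ be the sum of its heights. On the positive $x_1$-axis, the first group lies strictly below the others and determines a subspace $V'$ of dimension $q$. On the negative axis it lies strictly above them, and the others determine a subspace $V''$ of codimension $q$. Both subspaces are constant, by continuity.

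Suppose that $0\ne e\in V'\cap V''$. A blow-up $h$ of $v_{\tau_0}(e)$ at $0$ is a continuous selection of the linear functions $y^i\cdot x$, so it is homogeneous of degree one. It is subharmonic by \eqref{sub}, and in the plane this makes it convex. But $h(1,0)+h(-1,0)=y_1^1-y_1^i<0$ for some $i>1$, a contradiction. Hence $V=V'\oplus V''$.

The heights of a restriction of $v$ form a sub-multiset of the heights of $v$. Therefore, almost everywhere,
\[
\partial_1\tr(v|_{V'})\ge\partial_1\sigma,\qquad\partial_1\tr(v|_{V''})\le\partial_1(\tr v-\sigma).
\]
Consider a thin horizontal rectangle centered at $0$, with $\tau$ close to $\tau_0$. At each end, one of $V',V''$ is a step of the filtration and the other is a complement to it. So $\tr(v|_{V'})=\sigma$ and $\tr(v|_{V''})=\tr v-\sigma$ at both ends.

Integration in $x_1$ shows that these equalities hold throughout the rectangle, and that $v|_{V'}$ has the slopes of the first group. Since $v\le v|_{V'}\oplus v|_{V''}$ and the traces agree, the two filtrations are equal. Now repeat the argument on $V''$.
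\end{proof}

\section{Holomorphic curves with boundary on the torus}\label{s6}

\subsection{The contact sets}
We call the summands in Lemma \ref{split}, for all $t_0$ in one period, the \emph{blocks} at $(x_0,\tau_0)$. A block with slope $y$ \emph{lies over} $(x_0,y)\in\C^2$. Each block minimizes energy under the constraints given by its components of the $f$ and $g$. It is \emph{constrained} if one of these components is nonzero.

At a nearby point a block breaks up again, first into the graded pieces given by its distinct heights, and then by Lemma \ref{split}. Under these operations traces add, and small relative positions are the unions of those of the pieces.

For $j=0,1$, let
\[
\Sigma_j=\{(j-1)\pi<\theta<j\pi\}\subset\Sigma.
\]
The \emph{principal sheet} at a point of $\Sigma_j$ is the sheet of type $j$ given by the lift with $\theta$ in this interval. It is unique modulo $b$, and has degree $0$ or $-1$.

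\begin{lemma}\label{contact}
Let $\tau_0\notin\Per$. A constrained block at $(x_0,\tau_0)$ has the same jet as a principal sheet, and carries only the constraints of that sheet. For $\tau$ near $\tau_0$, the following holds.
\begin{enumerate}
\item Let the sheet be smooth, $t=u$, and let $\mathcal C$ be the set where its constraint is an equality. Then, almost everywhere, the number of slopes of the block lying on $\Sigma$ is $\one_{\mathcal C}$, and $\Delta\tr v=\one_{\mathcal C}\Delta u$.
\item At a cusp edge, the same holds on $\{\varrho>0\}$ with one term for each branch. On $\{\varrho<0\}$, the block is the sum of an unconstrained block and a filtration of rank one with height $u_f=u_g$. We call the latter \emph{pinched}.
\end{enumerate}
\end{lemma}
\begin{proof}
By duality, it is enough to treat upper constraints. If the component $f$ in the block is nonzero, then $v(f)\le u$, with equality at $x_0$. Both sides are differentiable there, so the slopes agree. Distinct sheets through one point have distinct slopes, because $\Sigma$ is embedded and $\tau_0\notin\Per$. So the block carries no other constraints. A cusp edge joining degrees $0$ and $-1$ is principal by \eqref{index}.

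Let the sheet be smooth. Lowering $v$ is admissible, so $v(f)$ is subharmonic. Suppose that $\Delta u(x_0)\le0$. As $0$ is a regular value of $\sin\theta$, the point $x_0$ is on the boundary of a disk where $\Delta u<0$. On this disk, $u-v(f)$ is nonnegative and strictly superharmonic, and it vanishes at $x_0$ together with its gradient. This contradicts Hopf's lemma. Thus $\Delta u(x_0)>0$, and the sheet is principal by \eqref{index}.

Comparison with $v-\varepsilon\eta$, and with the truncation of $v+\varepsilon\eta$ at $(f,u)$, gives
\[
0\le\Delta\tr v\le\Delta u.
\]
In particular, $\tr v\in W^{2,2}_{\rm loc}$. Unconstrained blocks have harmonic trace, and their slopes lie on $\Sigma$ only over a null set.

On $\mathcal C$, the jet of $u$ occurs with some multiplicity $k\ge1$. Near a point of multiplicity $k$, the function $\tr v$ differs by a harmonic function from the trace of a block of rank $k$. That trace equals $ku$ wherever the multiplicity is $k$. Hence $\Delta\tr v=k\Delta u$ almost everywhere on this set, which forces $k=1$. This proves (1).

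For (2), apply (1) at the points with $\varrho>0$. Where $\varrho<0$, we have $v(f)=-v^*(g)=u_f$ and $g(f)=1$. So $v$ splits along $\langle f\rangle\oplus\ker g$.
\end{proof}

Where a principal sheet meets no other sheet, we say that it is \emph{in contact} if its constraint is an equality. This does not depend on the local description. In degree $-1$, it means that $P_\tau(t)$ does not contain the kernel of $M(t)\to M(t+0)$. In degree $0$, it means that $P_\tau(t+0)$ is not contained in the image of this map.

Let $D_j(\tau)\subset\Sigma_j$ consist of the contact points of degree $0$ and the noncontact points of degree $-1$. Define the cycles
\[
\gamma_0(\tau)=\Gamma_{-\pi}+\partial[D_0(\tau)],\qquad\gamma_1(\tau)=\Gamma_0+\partial[D_1(\tau)].
\]

\begin{lemma}\label{nested}
Up to null sets, $D_0(\tau)$ decreases and $D_1(\tau)$ increases as $\tau$ increases through good values.
\end{lemma}
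\begin{proof}
Take a point of $\Sigma_j$ that does not lie over $Y$. As $\tau$ varies, the corresponding point of its principal sheet stays ordinary, and meets another sheet for only finitely many $\tau$. In each local description, \eqref{mono} shows that $v_\tau-j\tau$ is nondecreasing for $j=0$ and nonincreasing for $j=1$. The obstacle $u-j\tau$ is fixed. So for $j=0$, upper contact persists as $\tau$ increases, and lower contact persists as $\tau$ decreases. For $j=1$ the roles are reversed.
\end{proof}

\subsection{The filling curves}
A slope of a block is \emph{free} if it is not pinched and does not lie on $\Sigma$.

\begin{prop}\label{curve}
For good $\tau$, the free slopes form a holomorphic chain $\Lambda$ of finite area in $\C^2\setminus\Sigma$, and
\[
\partial\Lambda=\gamma_1(\tau)-\gamma_0(\tau).
\]
There is a finite set $Z\supset Z_\tau$ such that, near each point not over $Z$, the support of $\Lambda$ is contained in a single holomorphic graph over the $x$-plane.
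\end{prop}
\begin{proof}
Blocks over points outside $\Sigma$ are unconstrained. By Lemma \ref{cont}, they define a holomorphic chain outside $\Sigma\cup\Pi^{-1}(Z_\tau)$. For almost every $x$, its points are the gradients of the jumps of $\dim P_\tau$ off the front. So the chain is independent of the local descriptions, has bounded support, and has a bounded number of sheets.

We use two extension theorems. The first, due to Thullen, Remmert and Stein \cite[\S18]{Chi}, concerns an analytic curve in the complement of an irreducible curve $E$. It says that the closure is analytic if it does not contain all of $E$. This extends $\Lambda$ across $\Pi^{-1}(Z_\tau)\setminus\Sigma$.

The second, due to Alexander \cite{Ale}, concerns a conjugation-invariant analytic curve in the complement of $\R^2$ in an open subset of $\C^2$. It says that the closure is analytic. Where $\sin\theta\ne0$, the surface $\Sigma$ is real analytic and totally real, hence equal to $\R^2$ in suitable local holomorphic coordinates. We apply the theorem to the union of the support of $\Lambda$ and its conjugate. Where $\sin\theta=0$, we are not over $Z_\tau$ and all blocks are unconstrained, so $\Lambda$ extends directly.

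Thus the closure of the support is locally contained in an analytic curve without vertical components. By compactness, the area is finite. Off finitely many fibers, this curve is a smooth graph that meets $\Sigma$ in a regular analytic arc or not at all. This defines $Z$.

Near a point with $\sin\theta=0$, there is no contact. By the definition of $D_j$, the currents $\gamma_0$, $\gamma_1$ and $\partial\Lambda$ all vanish there.

Now let $q\in\Sigma_j$ be a point not over $Z_\tau$. Let $N(x)$ count the points of $\Lambda$ near $q$ over $x$. We claim that, with $D_j$ restricted to a neighborhood of $q$,
\begin{equation}\label{count}
N+(-1)^j\,\Pi_*[D_j]\quad\text{is constant almost everywhere.}
\end{equation}
Let $k$ be the total rank of the blocks over $q$. At a smooth sheet, Lemma \ref{contact} gives $N=k-\one_{\mathcal C}$. The second term in \eqref{count} is $\one_{\mathcal C}$ in degree $0$, and $\one_{\mathcal C}-1$ in degree $-1$. At a cusp edge, the sum in \eqref{count} is $k-1$ on both sides, the pinched slope accounting for the side $\varrho<0$. This proves the claim.

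Away from the closure of $\Lambda$ we have $N=0$, so \eqref{count} shows that $\one_{D_j}$ is locally constant there. Hence, near a point not over $Z$, the cycle $\partial\Lambda+(-1)^j\partial[D_j]$ is a multiple of the arc described above. Its projection vanishes by \eqref{count}, and $\Pi$ is injective on the arc, so the multiple is zero. Finally, a flat $1$-chain supported in a finite set vanishes.
\end{proof}

Since $\Omega$ is the area form on $\Lambda$, we have $\A(\gamma_1)-\A(\gamma_0)=\Area(\Lambda)$. Let $c(\tau)$ be the common imaginary part of $\A(\gamma_0)$ and $\A(\gamma_1)$. By Stokes' theorem,
\begin{equation}\label{ends}
\A(\gamma_j)=\A((j-1)\pi)+\int_{D_j}e^{i\theta}\,d\mu.
\end{equation}
Lemma \ref{nested} then shows that $c$ is nondecreasing, and that for good $\tau<\tau'$ and $j=0,1$,
\begin{equation}\label{flux}
c(\tau')-c(\tau)=\int_{D_j(\tau)\triangle D_j(\tau')}|\sin\theta|\,d\mu.
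\end{equation}

\begin{lemma}\label{chord}
The horizontal segment from $\A(\gamma_0)$ to $\A(\gamma_1)$ is contained in $\B$.
\end{lemma}
\begin{proof}
Let $s\in[(j-1)\pi,j\pi]$. On $\Sigma_j$, the function $\langle e^{i\theta},-ie^{is}\rangle=\sin(s-\theta)$ is positive exactly where $\theta<s$. By \eqref{ends}, the number $\langle\A(\gamma_j),-ie^{is}\rangle$ is therefore at most the support function of $\B$ in the direction $-ie^{is}$. These directions point to the left for $j=0$ and to the right for $j=1$. So every point of the segment satisfies all the support inequalities.
\end{proof}

\section{The area inequality and its equality case}\label{s7}

\subsection{A differential inequality}
For $c\in\R$, put
\[
\mathsf m(c)=\frac1{4\pi}\int_{\{\xi\in\R\,:\,\xi+ic\in\B\}}\frac{d\xi}{\sqrt{\xi^2+c^2+b^2}}.
\]

\begin{prop}\label{diff}
At every good $\tau$ where $c$ is differentiable, $c'(\tau)\,\mathsf m(c(\tau))\ge1$.
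\end{prop}
\begin{proof}
\emph{Step 1: the derivative in $\tau$.} Let $\sigma^\delta$ be the measure $\delta^{-1}|\sin\theta|\,d\mu$ restricted to $\bigcup_jD_j(\tau)\triangle D_j(\tau+\delta)$. By \eqref{flux}, its mass tends to $2c'(\tau)$ as $\delta\downarrow0$.

In a block at $(x_0,\tau)$ with $x_0\notin Z$, let $\delta\varphi^\delta$ be the relative position of $v_\tau$ and $v_{\tau+\delta}$. By \eqref{mono}, $0\le\varphi_i^\delta\le1$. If the block has constraints of type $j$, then $v_\tau$ and $v_{\tau+\delta}-j\delta$ minimize under the same constraints. So \eqref{cacc} and Lemmas \ref{contact} and \ref{nested} give
\[
\tfrac12\Delta\sum(\varphi_i^\delta-j)^2\ge|\nabla\varphi^\delta|^2,\qquad\Delta\sum\varphi_i^\delta=(-1)^j\,\Pi_*\sigma^\delta.
\]
Here $\sigma^\delta$ is restricted to the piece of $\Sigma$ near the point over which the block lies. By \eqref{sub}, the second Laplacian has no singular part on a fold. For an unconstrained block, the same formulas hold with $\sigma^\delta$ replaced by $0$. In all cases,
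\begin{equation}\label{psi}
\tfrac12\Delta\sum\big((\varphi_i^\delta)^2-\varphi_i^\delta\big)\ge|\nabla\varphi^\delta|^2-\tfrac12\Pi_*\sigma^\delta.
\end{equation}

The ordered $\varphi_i^\delta$ are locally bounded in $W^{1,2}$. Choose a sequence $\delta\to0$ along which $\sigma^\delta$ converges weakly to a measure $\sigma$, and the $\varphi_i^\delta$ converge weakly to functions $\varphi_i$. We do this in countably many blocks, which cover $\R^2\setminus Z$ and include their decompositions near almost every point.

Almost every free slope belongs to a jump of $P_\tau$ off the front. The values of $\varphi$ on the free slopes are therefore independent of the local description. They define a multivalued function on $\Lambda$, with one value for each unit of multiplicity.

On the nonfree slopes of a block of type $j$, we have $\varphi=j$. This is clear for a pinched slope. Near almost every contact point the block has rank one, and $\varphi^\delta=j$ wherever there is contact at both $\tau$ and $\tau+\delta$. The remaining part of the contact set has measure tending to zero, by \eqref{flux}.

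\emph{Step 2: the energy of $\varphi$.} Let $\Psi=\frac12\sum(\varphi_i^2-\varphi_i)$, summed over all slopes over $x$. The nonfree slopes contribute zero, so $\Psi$ is a well-defined, bounded, compactly supported function. Summing \eqref{psi} over the blocks and passing to the limit, we get
\[
\Delta\Psi\ge|\nabla\varphi|^2-\tfrac12\Pi_*\sigma\quad\text{on }\R^2\setminus Z,\qquad|\nabla\Psi|\le C|\nabla\varphi|.
\]
Test this inequality with $\eta^2$, where $\eta$ is a logarithmic cutoff that vanishes near $Z$ and has $\int|\nabla\eta|^2\to0$. The term $\int2\eta\nabla\eta\cdot\nabla\Psi$ is absorbed by the Cauchy--Schwarz inequality. Since $\Pi$ is conformal on $\Lambda$, we obtain
\begin{equation}\label{energy}
\int_\Lambda|\nabla\varphi|^2\le c'(\tau).
\end{equation}

\emph{Step 3: the level sets of $\varphi$.} For $0<s<1$, let $\Lambda_s$ be the part of $\Lambda$ where $\varphi<s$, and set $\gamma_s=\gamma_0+\partial\Lambda_s$.

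Near a point not over $Z$, the chain $\Lambda$ is carried by one graph $\Gamma$. Let $\varphi_1,\dots,\varphi_k$ be the $W^{1,2}$ functions from the blocks over this point. Away from $\Sigma_0$, nonfree slopes have $\varphi=1$, so
\[
\Lambda_s=\sum_i[\Gamma\cap\{\varphi_i<s\}].
\]
Near a point of $\Sigma_0$ they have $\varphi=0$, and we must subtract $k[\Gamma]-\Lambda$ from this sum. There $\partial\Lambda=-\gamma_0$. In both cases, therefore,
\[
\gamma_s=\sum_i\partial[\Gamma\cap\{\varphi_i<s\}].
\]
The finitely many points over $Z$ carry no further boundary. By the coarea formula, $\gamma_s$ is an integral cycle for almost every $s$, and its length $l(s)$ satisfies
\[
\int_s^{s'}l\le\int_{\Lambda_{s'}-\Lambda_s}|\nabla\varphi|.
\]

Define the nondecreasing functions
\[
\mathsf e(s)=\int_{\Lambda_s}|\nabla\varphi|^2,\qquad\xi(s)=\operatorname{Re}\A(\gamma_0)+\Area(\Lambda_s).
\]
The Cauchy--Schwarz inequality gives $l^2\le\mathsf e'\xi'$ almost everywhere. By Stokes' theorem, $\A(\gamma_s)=\xi(s)+ic$, and this point lies in $\B$ by Lemma \ref{chord}. Moreover,
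\[
\int_{\gamma_s}\lambda_J=\int_{\gamma_0}\lambda_J=\int_{\Gamma_{-\pi}}\lambda_J=\pm b,
\]
because $\omega_J$ vanishes on both $\Lambda$ and $\Sigma$. Lemma \ref{iso} now gives $\mathsf e'\xi'\ge4\pi\sqrt{\xi^2+c^2+b^2}$. Using \eqref{energy}, we conclude that
\[
1\le\int_0^1\mathsf e'\,ds\int_0^1\frac{\xi'\,ds}{4\pi\sqrt{\xi^2+c^2+b^2}}\le c'(\tau)\,\mathsf m(c(\tau)).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{s72}
First let $\Sigma$ be in the general position of Section \ref{s41}. Since $c$ is monotone, Proposition \ref{diff} gives
\[
a\le\int_0^ac'(\tau)\,\mathsf m(c(\tau))\,d\tau\le\int_\R\mathsf m(c)\,dc,
\]
which is \eqref{key}. The body $\B$ has perimeter $2\pi R$, so its area is at most $\pi R^2$. As the integrand in \eqref{key} is radially decreasing, we may replace $\B$ by the disk of radius $R$ centered at $0$. This gives
\[
a\le\tfrac12\big(\sqrt{R^2+b^2}-b\big),\qquad\text{that is,}\qquad R^2\ge4a(a+b)=4\pi^2r_1^2r_2^2.
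\]
Hence $\Area(\Sigma)=2\pi R\ge4\pi^2r_1r_2$. By approximation, this holds for all radii and all $\Phi$.

Suppose now that $\Sigma=\Phi(T_{r_1,r_2})$ attains equality, and put $a_k=\pi r_k^2$. Change the radii so that $a_k$ becomes $a_k-2\pi\varepsilon$, and apply $\Phi$. The velocity of this family, contracted with $\omega_J$, is a closed form on $\Sigma$ with period $-2\pi$ on both circles. The form $\iota_{\vec H}\omega_J=-d\theta$ has the same periods. After composing with a Hamiltonian flow, we therefore obtain a family $\Sigma_\varepsilon$ with normal velocity $\vec H$ at $\varepsilon=0$. By the inequality just proved, the function
\[
\Area(\Sigma_\varepsilon)-4\pi\sqrt{(a_1-2\pi\varepsilon)(a_2-2\pi\varepsilon)}
\]
is nonnegative, and it vanishes at $\varepsilon=0$. So its derivative vanishes there, which says that
\[
\W(\Sigma)=\pi^2\frac{a_1+a_2}{\sqrt{a_1a_2}}=2\pi^2\sqrt{1+b^2/R^2}.
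\]
This is the equality case of Theorem \ref{thm1}. Thus $\Sigma$ is a product torus up to a unitary motion. Its radii are determined by $R$ and $b$, so they are $r_1$ and $r_2$ in some order. The converse is clear. \qed

\begin{thebibliography}{99}
\bibitem{Ale} H. Alexander, \emph{Continuing 1-dimensional subvarieties}, Math. Ann. \textbf{191} (1971), 143--144.
\bibitem{Anc} H. Anciaux, \emph{An isoperimetric inequality for Hamiltonian stationary Lagrangian tori in $\C^2$ related to Oh's conjecture}, Math. Z. \textbf{241} (2002), 639--664.
\bibitem{Arn} V. I. Arnold, \emph{Singularities of caustics and wave fronts}, Kluwer, 1990.
\bibitem{AI} T. Asano and Y. Ike, \emph{Sheaf quantization and intersection of rational Lagrangian immersions}, Ann. Inst. Fourier \textbf{73} (2023), 1533--1587.
\bibitem{BDM} C. Breiner, B. K. Dees, and C. Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, arXiv:2408.02783.
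\bibitem{Chi} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.
\bibitem{DR} T. Darvas and Y. A. Rubinstein, \emph{A minimum principle for Lagrangian graphs}, Comm. Anal. Geom. \textbf{27} (2019), 857--876.
\bibitem{ELS} C. G. Evans, J. D. Lotay, and F. Schulze, \emph{Remarks on the self-shrinking Clifford torus}, J. Reine Angew. Math. \textbf{765} (2020), 139--170.
\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.
\bibitem{Gui} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque \textbf{440} (2023).
\bibitem{GKS} S. Guillermou, M. Kashiwara, and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012), 201--245.
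\bibitem{IO} H. Iriyeh and H. Ono, \emph{Almost all Lagrangian torus orbits in $\C P^n$ are not Hamiltonian volume minimizing}, arXiv:1512.01940.
\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336} (2015), 853--903.
\bibitem{LY} J. Lee and E. Yeon, \emph{The Lagrangian Willmore conjecture in $\C^2$}, arXiv:2611.39701.
\bibitem{LiYau} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.
\bibitem{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. (2) \textbf{179} (2014), 683--782.
\bibitem{Min} W. P. Minicozzi II, \emph{The Willmore functional on Lagrangian tori: its relation to area and existence of smooth minimizers}, J. Amer. Math. Soc. \textbf{8} (1995), 761--791.
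\bibitem{NW} R. Ni and P. Wang, \emph{The Willmore conjecture for $2$-tori in the $n$-sphere}, arXiv:2612.14351.
\bibitem{Oh} Y.-G. Oh, \emph{Volume minimization of Lagrangian submanifolds under Hamiltonian deformations}, Math. Z. \textbf{212} (1993), 175--192.
\bibitem{STZ} V. Shende, D. Treumann, and E. Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. \textbf{207} (2017), 1031--1133.
\bibitem{SY} J. P. Solomon and A. M. Yuval, \emph{Geodesics of positive Lagrangians from special Lagrangians with boundary}, arXiv:2006.06058.
\bibitem{Vit} C. Viterbo, \emph{Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. \textbf{13} (2000), 411--431.
\end{thebibliography}

\end{document}
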